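\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\ZZ{{\mathcal Z}}
\def\Aut{\operatorname{Aut}}

\title{The boundary of a coarse median space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compact boundary for every graph of bounded valence that
carries a coarse median of finite rank. The boundary depends only on the
coarse median: quasi-isometries that coarsely preserve medians induce
homeomorphisms. It is a $Z$-set in a compactification of any uniformly
contractible model, it is the Gromov boundary when the graph is hyperbolic,
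and it turns products into joins. As an application, every right-angled
Coxeter group has an $E\ZZ$-boundary on which its whole automorphism group
acts.
\end{abstract}

\section{Introduction}

The Gromov boundary of a hyperbolic group owes much of its usefulness to two
properties. It is natural: quasi-isometries, and in particular automorphisms,
extend to it. It also records the topology of the group at infinity, in the
following sense.

\begin{thm}[Bestvina-Mess \cite{BM}]
A Rips complex of a hyperbolic group with large parameter, together with the
Gromov boundary, is a compact absolute retract in which the boundary is a
$Z$-set.
\end{thm}

Bestvina \cite{Be} took the second property as the definition of a
{\it $\ZZ$-structure} and asked which groups have one. When the group action
extends to the boundary one speaks of an {\it $E\ZZ$-structure} \cite{FL}.
Visual boundaries provide these for CAT(0) groups. Mapping class groups were
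treated recently by Hamenst\"adt \cite{Ha} and by Durham, Minsky and Sisto, who
proved more.

\begin{thm}[\cite{DMS}]\label{dms}
Colorable hierarchically hyperbolic groups admit $\ZZ$-structures.
\end{thm}

Naturality is harder to keep once there are flats. For visual boundaries it
fails already for products \cite{BR}, and Gromov's question whether a CAT(0)
group determines its boundary has a negative answer.

\begin{thm}[Croke-Kleiner \cite{CK}]
There is a right-angled Artin group that acts geometrically on two CAT(0)
spaces whose visual boundaries are not homeomorphic.
\end{thm}

The Morse boundary \cite{CS,Co} restores naturality, but gives up compactness.
This leaves the problem of finding, beyond hyperbolic groups, a boundary with
both properties.

We solve this problem for Bowditch's {\it coarse median spaces} \cite{B1} of
finite rank. They include hyperbolic groups, cocompactly cubulated groups,
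mapping class groups and all hierarchically hyperbolic groups \cite{BHS}. By a
{\it coarse median graph} we mean a connected graph of bounded valence with a
coarse median of finite rank on its vertex set $V$. A {\it convex embedding}
is a quasi-isometric embedding that coarsely preserves medians and has
quasi-convex image. Between hyperbolic graphs these are exactly the
quasi-isometric embeddings.

\begin{main}
Every coarse median graph $V$ has a metrizable compactification
$\overline V=V\cup\partial V$ with the following properties.
\begin{enumerate}[(1)]
\item Every convex embedding $f:V\to V'$ extends continuously to
  $\overline V$ and induces an embedding $\partial V\to\partial V'$, which
  does not change if $f$ is moved a bounded distance. In particular,
  quasi-isometries that coarsely preserve medians induce homeomorphisms.
\item If $V$ is the 1-skeleton of a uniformly contractible simplicial complex
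  $X$, then $\overline X=X\cup\partial V$ is a compact absolute retract of the
  same dimension as $X$, the boundary $\partial V$ is a $Z$-set in
  $\overline X$, and the nullity condition holds.
\end{enumerate}
\end{main}

The proof is in Section \ref{boundary}. In Section \ref{consequences} we check
that $\partial V$ is the Gromov boundary when $V$ is hyperbolic, and that the
boundary of a product is the join of the boundaries. For groups we get the
following.

\vskip 0.3cm\noindent
{\bf Theorem \ref{groups}.} {\it Suppose $G$ has a coarsely equivariant coarse
median of finite rank and acts geometrically on a contractible simplicial
complex. Then $\partial G$ is an $E\ZZ$-boundary of $G$, and every automorphism
of $G$ that coarsely preserves the median extends to it.}
\vskip 0.3cm

This covers all hierarchically hyperbolic groups, so colorability can be
dropped from Theorem \ref{dms}. The main point, however, is the last clause.
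By a theorem of Fioravanti \cite{Fi} it applies to all automorphisms of
right-angled Coxeter groups and to all untwisted automorphisms of right-angled
Artin groups.

An example shows what has to be done. Let $F_2=\langle a,b\rangle$, and let
$\phi$ be the automorphism of $F_2\times F_2$ given by $a\mapsto ab$,
$b\mapsto b$ on the first factor and by the identity on the second. The
sequences $(a^nb^{n^2},b^{n^2})$ and $(a^{n^2},b^{n^2})$ have the same limit
in the visual boundary. Their images under $\phi$ do not, because the ratio
$s_1/s_2$ of the lengths of the two coordinates tends to 1 for the first and
to 2 for the second. The remedy is to record
$\log\log s_1-\log\log s_2$ in place of the ratio. Observe that:
\begin{itemize}
\item Far from the origin, this quantity hardly changes when the factors are
  distorted by quasi-isometries.
\item It stays constant if both coordinates are shortened from the far end, at
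  unit speed in the $\log\log$ scale.
\end{itemize}
The first observation gives naturality and the second gives the $Z$-set
homotopy.

In general there are no coordinates, but we can still erode the interval
between the base point and a point $x$ from the far end. Each point $a$ of the
interval survives for a certain time $\tau_x(a)$, and we compactify by the
functions $\tau_x$ up to additive constants. The argument rests on two lemmas.
\begin{itemize}
\item Lemma \ref{compare}: if two eroded intervals agree up to a bounded
  error, then their long-lived points have almost the same remaining
  lifetimes.
\item Lemma \ref{transport}: a map that coarsely preserves intervals commutes
  with erosion, up to a bounded error in space and an arbitrarily small error
  in time.
\end{itemize}

Slowly varying slopes were used for products by Tirel \cite{Ti} and for
semidirect products with $\Z$ by Guilbault, Healy and Pietsch \cite{GHP}.
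Erosion is a relative of the normal cube paths of Niblo and Reeves \cite{NR}.
The boundaries in \cite{DHS,Ha,DMS} are built from a hierarchy of hyperbolic
spaces, or from a metric derived from one. We use only the median.

\section{Review}\label{review}

A closed subset $Z$ of a compact metrizable space $\overline X$ is a
{\it $Z$-set} if there is a homotopy of $\overline X$ that starts at the
identity and has image in $X=\overline X-Z$ at all later times. When $X$ has a
proper metric, the {\it nullity condition} says that subsets of $X$ of bounded
diameter become arbitrarily small in $\overline X$ as they leave compact sets.
A {\it $\ZZ$-structure} on a group $G$ is such a pair $(\overline X,Z)$, with
$\overline X$ a finite-dimensional absolute retract (AR) and with a geometric
action of $G$ on $X$. Torsion is allowed, as in \cite{Dr}. It is an
{\it $E\ZZ$-structure} if the action extends to $\overline X$. We say $X$ is
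{\it uniformly contractible} if for every $s$ there is $s'$ such that every
subset of diameter $\leq s$ contracts in its $s'$-neighborhood.

For median algebras and coarse medians see \cite{B1}. In a median algebra put
$a\wedge_p b=\mu(p,a,b)$. This operation is commutative, associative and
idempotent. If the rank is at most $r$, with $r\geq2$, then the
$\wedge_p$-product of a finite set equals the product of at most $r$ of its
members. Indeed, if none of $w_1,\dots,w_k$ can be omitted, then for each $i$
some wall separates $\{p,w_i\}$ from the other $w_j$, and for $k\geq3$ these
walls pairwise cross.

Let $V$ be the vertex set of a connected graph of bounded valence, with the
path metric $d$. A {\it coarse median of rank $\leq r$} is a map
$\mu:V^3\to V$ such that:
\begin{itemize}
\item $\mu$ is $L$-Lipschitz in each variable, for some $L\geq 1$.
\item For every finite $A\subset V$ there are a finite median algebra $\Pi$ of
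  rank $\leq r$ and maps $A\to\Pi\to V$, such that the second map preserves
  medians and the composition is the inclusion, both up to an error that
  depends only on the cardinality of $A$.
\end{itemize}
We take $r\geq2$. After a bounded change we may assume that $\mu$ is symmetric
and that $\mu(a,a,b)=a$. Every identity of median algebras holds in $V$ up to
a bounded error. Likewise, a $\wedge_p$-product of $r+1$ points is a bounded
distance from the product of $r$ of them. Products are bracketed from the
left.

The {\it interval} $[p,w]$ is the set $\{\mu(p,w,c)\mid c\in V\}$. It lies in
the ball of radius $Ld(p,w)$ about $p$. Applying $\mu(p,w,\cdot)$ to an edge
path gives a sequence from $p$ to $w$ in $[p,w]$ with jumps of size $\leq L$.
A set is {\it quasi-convex} if the intervals between its points lie in a
bounded neighborhood of it.

A coarse median induces a median on every asymptotic cone. We will use the
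following fact once.

\begin{thm}[{Bowditch \cite[Theorem 6.9]{B2}}]\label{cone}
Every asymptotic cone of a geodesic coarse median space of finite rank has a
bi-Lipschitz equivalent median metric with the same median. In that metric
$\mu(a,b,c)=b$ implies $d(a,c)=d(a,b)+d(b,c)$.
\end{thm}

\noindent{\it Convention.} The letter $C$ and the word {\it bounded} refer to
constants that depend only on the coarse median graphs, base points and convex
embedding under discussion. We write $a\approx b$ if $d(a,b)\leq C$. For
nonnegative numbers or functions, $A\lesssim_K B$ means $A\leq K(1+B)$, while
$A\lesssim B$ means $A\lesssim_C B$, and $A\asymp B$ means
$A\lesssim B\lesssim A$.

\section{Erosion lemmas}

\subsection{Gates and joins}

Statements related to the next two lemmas appear in \cite{B3,SW}. We prove the
versions we need.

\begin{lemma}\label{gate}
There is an integer $\kappa\geq1$ with the following property. For every
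$p\in V$ and every nonempty $W\subset V$ there are $w_1,\dots,w_r\in W$ such
that $m=w_1\wedge_p\dots\wedge_p w_r$ satisfies $d(m,m\wedge_pw)\leq\kappa$
for all $w\in W$.
\end{lemma}

\begin{proof}
We drop the subscript $p$, and call a product of $r$ elements of $W$ a
{\it meet}. The {\it defect} of a meet $m$ is $\max_{w\in W}d(m,m\wedge w)$.
It is an integer, at most $Ld(p,m)$. Let $m_0$ be a meet of least defect
$\sigma$. Given a meet $m_i$, choose $v_i\in W$ with
$d(m_i,m_i\wedge v_i)\geq\sigma$, and then a meet
$m_{i+1}\approx m_i\wedge v_i$. Thus
$$d(m_i,m_{i+1})\geq\sigma-C.$$
Up to an error $C_n$ independent of $p$ and $W$, each $m_i$ with $i\leq n$
equals $m_0\wedge v_0\wedge\dots\wedge v_{i-1}$. After enlarging $C_n$, this
gives
$$d(\mu(m_i,m_j,m_k),m_j)\leq C_n,\qquad d(m_i,m_0\wedge m_i)\leq C_n
\qquad(i\leq j\leq k\leq n).$$
If $m_i=w_1\wedge\dots\wedge w_r$, then
$m_0\wedge m_i\approx(m_0\wedge w_1)\wedge\dots\wedge(m_0\wedge w_r)$, and
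every factor on the right is within $\sigma$ of $m_0$. Hence
$d(m_0,m_i)\leq C(\sigma+1)+C_n$.

Suppose $\sigma\to\infty$ along some sequence of pairs $(p,W)$. Pass to the
asymptotic cone with base points $m_0$ and scales $\sigma$. We obtain an
infinite bounded sequence $(m_i)$ in the cone with $d(m_i,m_{i+1})\geq1$ and
$\mu(m_i,m_j,m_k)=m_j$ for $i<j<k$. This contradicts Theorem \ref{cone}.
\end{proof}

Fix $\kappa$ and a base point $o$. From now on $\wedge=\wedge_o$,
$|a|=d(o,a)$, and
$$u(a,w)=d(a,[o,w]),\qquad U_A(w)=\max_{a\in A}u(a,w)$$
for finite $A\subset V$, with $U_\emptyset=0$. We record four properties.
\begin{enumerate}[(U1)]
\item $u(a,w)\leq|a|=u(a,o)$ and $u(a,a)=0$. The function $u$ is 1-Lipschitz
  in $a$ and $L$-Lipschitz in $w$.
\item $u(a,w)\leq d(a,a\wedge w)\lesssim u(a,w)$.
\item $u(a,w)\lesssim u(a,b)+u(b,w)$.
\item $d(a,b)\lesssim u(a,b)+u(b,a)$.
\end{enumerate}
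Here (U1) is immediate, and (U2) holds because $c\wedge w\approx c$ for
$c\in[o,w]$. For (U3), replace $b$ by $b\wedge w$ using (U1) and (U2), and
note that $[o,b\wedge w]$ lies in a bounded neighborhood of $[o,w]$ by
associativity. For (U4), compare both points with $a\wedge b$.

\begin{lemma}\label{points}
\begin{enumerate}[(1)]
\item For every $a\in V$ and $s\geq0$ there is $a'$ with $d(a,a')\lesssim s$
  such that $u(a,w)\leq s$ implies $u(a',w)\leq\kappa$.
\item There is a constant $C_0$ such that, if $0\leq s\leq D$ and
  $|b|\geq C_0(D+1)$, then there is $a$ with $\bigl||a|-s\bigr|\leq C_0$ such
  that $u(b,w)\leq D$ implies $u(a,w)\leq\kappa$.
\item If $A$ is finite and nonempty and $U_A(x)\leq s$ for some $x$, then there
  is $z\in V$ with $u(z,\cdot)\lesssim U_A\lesssim s+u(z,\cdot)$.
\end{enumerate}
\end{lemma}

We use (3) only with $s$ bounded, and then call $z$ a {\it join} of $A$.

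\begin{proof}
(1) Apply Lemma \ref{gate} to $p=o$ and $W=\{w\mid u(a,w)\leq s\}$, and call
the result $a'=w_1\wedge\dots\wedge w_r$. The implication follows from (U2).
Since $a\in W$ we have
$a'\approx a\wedge a'\approx(a\wedge w_1)\wedge\dots\wedge(a\wedge w_r)$, and
$d(a,a\wedge w_i)\lesssim s$ for every $i$.

(2) Apply (1) to $b$ and $D$ to get $b'$. If $C_0$ is large then $|b'|\geq D$,
so there is $c\in[o,b']$ with $\bigl||c|-s\bigr|\leq L$. By (U3),
$u(b,w)\leq D$ implies $u(c,w)\leq C$. Now apply (1) to $c$ and $C$.

(3) Apply Lemma \ref{gate} to $p=x$ and $W=A$, to get
$z=a_1\wedge_x\dots\wedge_xa_r$. Given $w$, replacing each $a_i$ by
$a_i\wedge w$ moves $z$ a distance $\lesssim U_A(w)$. The new point is a
bounded distance from $[o,w]$, because intervals in median algebras are
convex. This is the first inequality. For the second, let $a\in A$,
$b=a\wedge x$ and $z'=\mu(x,z,b)$. Then $d(a,b)\lesssim s$, and so
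$d(z,z')\lesssim s$. In a median algebra $b\in[o,x]$ and $z'\in[b,x]$ imply
$b\in[o,z']$, so $b\wedge z'\approx b$. Thus $u(a,z)\lesssim s$, and (U3)
finishes the proof.
\end{proof}

\subsection{Lifetimes}

We measure size on the scale $h(s)=2+\log\log(s+e)$, and write $h(a)$ for
$h(|a|)$. Thus $h\geq2$. Linear distortion is negligible on this scale: for
each $K\geq1$,
\begin{equation}\label{slow}
h(Ks+K)-h(s)=O(e^{-h(s)}).
\end{equation}
For $a\in V$ and $D\geq0$ define the {\it gain}
$$g(a,D)=\min\Bigl\{h(D)-h(a),\ \frac1{h(a)}\Bigr\}-\frac1{h(a)^3}.$$
It is less than $1/h(a)$. As a function of $h(a)$ and $h(D)$ it is 1-Lipschitz
in each variable, decreasing in the first and nondecreasing in the second. The
cap $1/h(a)$ makes erosion nearly continuous far from $o$. The term
$1/h(a)^3$ will pay for the errors in \eqref{slow}.

\begin{definition}
A {\it step} at $a$ is a pair $(D,B)$, where $D\geq\kappa$ is an integer with
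$g(a,D)>0$ and $B$ is a finite nonempty set of points $b$ with $|b|>D$, such
that for all $w$
$$U_B(w)\leq D\quad\Longrightarrow\quad u(a,w)\leq\kappa.$$
\end{definition}

So an interval $[o,w]$ that comes within $D$ of all points of $B$ must come
within $\kappa$ of $a$. Every $b\in B$ satisfies
\begin{equation}\label{rise}
h(b)>h(D)>h(a)+h(a)^{-3}.
\end{equation}

\begin{definition}
For $x\in V$ let $I_x=\{a\mid u(a,x)\leq\kappa\}$. This is a finite set
containing $o$ and $x$. The {\it lifetime} $\tau_x(a)$ is $-\infty$ for
$a\notin I_x$. For $a\in I_x$ it is defined by decreasing induction on $|a|$,
as the largest of 0 and the numbers $g(a,D)+\min_B\tau_x$, where $(D,B)$ is a
step at $a$. Put
$$T(x)=\tau_x(o),\qquad S(x,t)=\{a\in I_x\mid\tau_x(a)\geq t\},\qquad
U_{x,t}=U_{S(x,t)}.$$
\end{definition}

The set $S(x,t)$ is the interval eroded for time $t$. For $t\leq0$ it is
$I_x$, and by (U3)
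\begin{equation}\label{zero}
u(x,\cdot)\leq U_{x,0}\lesssim u(x,\cdot).
\end{equation}
Only finitely many steps have $B\subset I_x$, so when $\tau_x(a)>0$ there is an
{\it optimal} step at $a$, realizing the maximum. If a step at $a$ has
$B\subset I_x$ then $a\in I_x$, since $D\geq\kappa$. Therefore
\begin{equation}\label{step}
\tau_x(a)\geq g(a,D)+\min_B\tau_x
\end{equation}
for every $x$, every $a$ and every step at $a$.

\begin{lemma}\label{test}
Suppose $|a|>\kappa$ and $D\geq\kappa$ is an integer with $g(a,D)>0$. If
$U_{x,t}(w)\leq D$ implies $u(a,w)\leq\kappa$, then
$\tau_x(a)\geq t+g(a,D)$.
\end{lemma}

\begin{proof}
Let $B=\{b\in S(x,t)\mid |b|>D\}$. By (U1), $U_B(w)\leq D$ implies
$U_{x,t}(w)\leq D$. If $B$ were empty, $w=o$ would give $|a|\leq\kappa$. So
$(D,B)$ is a step at $a$, and \eqref{step} applies.
\end{proof}

\begin{lemma}\label{size}
$\tau_x(a)+h(a)\leq h(x)+C$ and $|T(x)-h(x)|\leq C$.
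\end{lemma}

\begin{proof}
If $\tau_x(a)=0$, the first inequality follows from $|a|\leq L|x|+\kappa$. The
general case follows by decreasing induction on $|a|$, since
$g(a,D)\leq h(b)-h(a)$ for every step $(D,B)$ at $a$ and $b\in B$. It remains
to bound $T(x)$ from below.

Let $b$ be a point with $H=h(b)\geq H_0$, where $H_0$ is a large constant.
Apply Lemma \ref{points}(2) with $D=\lfloor|b|/C_0\rfloor-1$ and
$h(s)=H-1/H$. By \eqref{slow},
$$h(D)=H-O(e^{-H}),\qquad h(a)=H-1/H+O(e^{-H}).$$
So $(D,\{b\})$ is a step at $a$, and
$$\frac1{2H}\leq H-h(a)\leq1,\qquad g(a,D)\geq H-h(a)-\frac2{H^3}.$$
We may assume $h(x)\geq H_0$. Start at $x$ and repeat this until reaching a
point $b$ with $H_0-1\leq h(b)<H_0$. The losses $2/H^3\leq4(H-h(a))/H^2$ add
up to at most $4\int_2^\infty H^{-2}\,dH=2$. Hence
$\tau_x(b)\geq h(x)-H_0-2$. Finally $(|b|-1,\{b\})$ is a step at $o$, so
$T(x)\geq\tau_x(b)$.
\end{proof}

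\subsection{Bounded errors are forgotten}

\begin{lemma}\label{compare}
For every $K\geq1$ and $\delta>0$ there is $N$ with the following property.
Suppose $t\geq0$, $t'\in\R$ and $U_{x,t}\lesssim_KU_{x',t'}$. Put
$\theta=\tau_x-t$ and $\theta'=\tau_{x'}-t'$. Then
$$\theta'(a)\geq\theta(a)-\delta$$
provided that either (i) $|a|\geq N$ and $\theta(a)\geq\delta$, or (ii)
$\theta(a)\geq N$.
\end{lemma}

\begin{proof}
Let $N_0>\kappa$ be a large integer, depending on $K$ and $\delta$. In
particular we require that all gains at points $a$ with $|a|\geq N_0$ are less
than $\delta/3$.

{\it Claim 1.} If $|a|\geq N_0$ and $\theta(a)\geq2\delta/3$, then
$\theta'(a)\geq0$.

Take an optimal step $(D,B)$ at $a$ for $\tau_x$. Each $b\in B$ has
$\theta(b)>\delta/3$, so it has an optimal step $(D_b,B_b)$, and
$B_b\subset S(x,t)$. Let $D^*=\min_bD_b$ and $D'=\lfloor D^*/K\rfloor-1$.
Using \eqref{rise} twice we get $h(D^*)\geq h(a)+\frac32h(a)^{-3}$. By
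\eqref{slow}, if $N_0$ is large then $D'\geq\kappa$ and $g(a,D')>0$. Now
$$U_{x',t'}(w)\leq D'\ \Rightarrow\ U_{x,t}(w)\leq D^*\ \Rightarrow\
U_B(w)\leq\kappa\ \Rightarrow\ u(a,w)\leq\kappa,$$
and the claim follows from Lemma \ref{test}.

{\it Claim 2.} Under the same assumptions, $\theta'(a)\geq\theta(a)-\delta$.

We use decreasing induction on $|a|$. If $\theta(a)\leq\delta$, Claim 1
suffices. Otherwise every point of an optimal step at $a$ satisfies the
assumptions, hence the conclusion. Apply \eqref{step} to $x'$ and that same
step.

The last argument also shows, by decreasing induction, that
$\theta'(a)\geq\theta(a)-\delta$ whenever
$\theta(a)\geq\delta+\max\{N_0-|a|,0\}$. Indeed, a step has gain less than 1
and raises the distance from $o$ by at least 1. Take $N=N_0+\delta$.
\end{proof}

\subsection{Passing to another space}

Let $V'$ be a second coarse median graph, with its own $o'$, $\kappa'$, $u'$
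and so on.

\begin{lemma}\label{transport}
For every $K_0\geq 1$ and $\delta>0$ there is $K$ with the following property.
Let $x\in V$ and $x'\in V'$, and let $\phi:I_x\to V'$ and $\psi:V'\to V$ be
maps such that, for all $a\in I_x$ and $w\in V'$,
\begin{itemize}
\item $u(a,\psi w)\lesssim_{K_0}u'(\phi a,w)\lesssim_{K_0}u(a,\psi w)$,
\item $|\phi a|\lesssim_{K_0}|a|$ and $u(x,\psi w)\lesssim_{K_0}u'(x',w)$.
\end{itemize}
Then $U_{x,t}\circ\psi\lesssim_KU'_{x',t-\delta}$ for all $t$.
\end{lemma}

\begin{proof}
For $a\in I_x$, apply Lemma \ref{points}(1) in $V'$ to $\phi a$ with
$s=K_0(1+\kappa)$. We get a point $a'$, and a constant $K_1$ depending on
$K_0$, such that
\begin{equation}\label{prime}
\begin{gathered}
u(a,\psi w)\leq\kappa\ \Rightarrow\ u'(a',w)\leq\kappa',\\
u(a,\psi w)\lesssim_{K_1}u'(a',w),\qquad |a'|\lesssim_{K_1}|a|.
\end{gathered}
\end{equation}
Using \eqref{zero}, choose $K_2\geq\kappa+K_1(1+\kappa')$, depending on $K_0$,
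so that $U_{x,0}\circ\psi\lesssim_{K_2}U'_{x',0}$. Put
$\ell(a)=e^{-h(a)/2}$. We will show that if $N$ is large in terms of $K_2$,
then
\begin{equation}\label{claim}
u(a,\psi w)\lesssim_{K_2}U'_{x',\,\tau_x(a)-\ell(a)}(w)
\qquad\text{for all $a\in I_x$ with $|a|\geq N$.}
\end{equation}
This proves the lemma: we may assume that $\ell(a)\leq\delta$ for $|a|\geq N$,
and the remaining points satisfy $u(a,\cdot)\leq N$.

We prove \eqref{claim} by decreasing induction on $|a|$. If $\tau_x(a)=0$ or
$|a'|\leq\kappa'$, it holds by the choice of $K_2$. Otherwise let $(D,B)$ be an
optimal step at $a$, with gain $g$, and put $H=h(a)$. By \eqref{rise}, every
$b\in B$ has $\ell(b)\leq\ell(a)-\Delta$, where
$\Delta=\frac14H^{-3}e^{-H/2}$. So by induction
\begin{equation}\label{induct}
U_B\circ\psi\lesssim_{K_2}U'_{x',s},\qquad\text{where }
s=\tau_x(a)-\ell(a)+\Delta-g.
\end{equation}

{\it Case 1: $g\leq\Delta$.} Then $s\geq\tau_x(a)-\ell(a)$, so it suffices to
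show that $u(a,\psi w)\leq K_2(1+U'_{x',s}(w))$. If the right side is at most
$D$, then $u(a,\psi w)\leq\kappa\leq K_2$ by \eqref{induct}. If not, use
$u(a,\psi w)\leq|a|<D$.

{\it Case 2: $g>\Delta$.} Let $D'=\lfloor D/K_2\rfloor-1$. By \eqref{induct}
and \eqref{prime}, $U'_{x',s}(w)\leq D'$ implies $u'(a',w)\leq\kappa'$. By
\eqref{slow}, $g(a',D')\geq g-O(e^{-H})$. So for large $N$ we have
$D'\geq\kappa'$ and $g(a',D')\geq g-\Delta>0$. Lemma \ref{test} gives
$$\tau'_{x'}(a')\geq s+g-\Delta=\tau_x(a)-\ell(a),$$
and \eqref{claim} follows from \eqref{prime}.
\end{proof}

\section{The boundary}\label{boundary}

\subsection{The compactification}

Let $c_0(V)$ be the space of real functions on $V$ that vanish at infinity,
with the sup norm. Define $F:V\to c_0(V)$ by
$$F(x)(a)=\exp\bigl(\tau_x(a)-T(x)\bigr).$$
By Lemma \ref{size},
\begin{equation}\label{decay}
0\leq F(x)(a)\leq e^{C-h(a)},
\end{equation}
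so the image of $F$ has compact closure. Let $\partial V$ be the set of limits
of sequences $F(x_n)$ with $|x_n|\to\infty$. We identify
$\overline V=V\cup\partial V$ with the closure of the graph of $F$ in
$V^+\times c_0(V)$, where $V^+$ is the one-point compactification. Two
sequences $x_n,y_n$ going to infinity are {\it asymptotic} if
$\|F(x_n)-F(y_n)\|\to0$.

Note that $a\in S(x,T(x)-R)$ if and only if $F(x)(a)\geq e^{-R}$. So if $x_n$
and $y_n$ are asymptotic, then for fixed $R$ and $\delta>0$
\begin{equation}\label{easy}
S(x_n,T(x_n)-R)\subset S(y_n,T(y_n)-R-\delta)\qquad\text{for large }n.
\end{equation}
The next proposition is a converse that tolerates bounded errors.

\begin{prop}\label{close}
For every $K\geq1$ and $0<\delta<1$ there is $M$ with the following property.
Suppose $t,t'\geq0$, $T(x)-t\geq M$, and
$$U_{x,t}\lesssim_KU_{x',t'-\delta},\qquad
U_{x',t'}\lesssim_KU_{x,t-\delta}.$$
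Then $T(x)-t$ and $T(x')-t'$ differ by at most $2\delta$, and
$\|F(x)-F(x')\|\leq C\delta$. The constant $C$ does not depend on $K$ or
$\delta$.
\end{prop}

\begin{proof}
Let $\theta=\tau_x-t$ and $\theta'=\tau_{x'}-t'$. By Lemma \ref{compare}(ii),
applied in both directions, $|\theta(a)-\theta'(a)|\leq2\delta$ whenever the
larger of the two numbers is at least $N$. If $M\geq N$ this includes $a=o$,
which is the first statement. At all such points the ratio of $F(x)(a)$ and
$F(x')(a)$ lies between $e^{-4\delta}$ and $e^{4\delta}$, so by \eqref{decay}
their difference is at most $C\delta$. At the other points both values are at
most $e^{N+2-M}$, which is less than $\delta$ for large $M$.
\end{proof}

Taking $t=t'=0$ and using \eqref{zero}, we obtain:

\begin{cor}\label{null}
If $|x_n|\to\infty$ and $\sup d(x_n,y_n)<\infty$, then $x_n$ and $y_n$ are
asymptotic and $T(x_n)-T(y_n)\to0$.
\end{cor}

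\subsection{The boundary is natural}

Let $f:V\to V'$ be a convex embedding.

\begin{lemma}\label{projection}
There is a map $\pi:V'\to V$ such that, for all $a\in V$ and $w\in V'$,
$$u'(fa,w)\asymp u(a,\pi w)\qquad\text{and}\qquad
d(w,f\pi w)\lesssim d(w,f(V)).$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{gate} in $V'$ to $p=w$ and $W=f(V)$. By quasi-convexity the
resulting point $m$ is a bounded distance from $f(V)$. Choose $\pi w$ with
$f\pi w\approx m$. For $v\in f(V)$ we have $m\approx\mu'(w,m,v)$, and the last
point is within $L'd(w,v)$ of $w$. This is the second statement.

In a median algebra $\mu(p,q,w)=\mu(p,q,m\wedge_wp\wedge_wq)$. Taking $p=fo$
and $q=fa$ gives
$$\mu'(o',fa,w)\approx\mu'(fo,fa,w)\approx\mu'(fo,fa,m)\approx
f(a\wedge\pi w).$$
The first statement now follows from (U2).
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
By Lemma \ref{projection}, $\pi f$ is a bounded distance from the identity.
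Every $b\in I'_{fx}$ is a bounded distance from $f(V)$, so $b\approx f\pi b$
and
$$u'(b,w)\asymp u(\pi b,\pi w)\asymp u'(b,f\pi w).$$
Thus Lemma \ref{transport} applies from $(V,x)$ to $(V',fx)$ with
$(\phi,\psi)=(f,\pi)$, and from $(V',fx)$ to $(V,x)$ with
$(\phi,\psi)=(\pi,f)$. Also $U'_{fx,t}\asymp U'_{fx,t}\circ f\pi$. So for
every $\delta>0$ there is $K$ such that, for all $x$ and $t$,
\begin{equation}\label{sandwich}
U_{x,t+\delta}\circ\pi\ \lesssim_K\ U'_{fx,t}\ \lesssim_K\
U_{x,t-\delta}\circ\pi.
\end{equation}

Suppose $x_n$ and $y_n$ are asymptotic. Fix a small $\delta$ and a large $R$,
and put $t=T(x_n)-R$ and $t'=T(y_n)-R$. For large $n$, \eqref{sandwich} and
\eqref{easy} give
$$U'_{fx_n,t}\ \lesssim_K\ U_{x_n,t-\delta}\circ\pi\ \leq\
U_{y_n,t'-2\delta}\circ\pi\ \lesssim_K\ U'_{fy_n,t'-3\delta},$$
and the same holds with the two sequences exchanged. Here $K$ does not depend
on $R$, and $T'(fx_n)-t\geq R-C$ by Lemma \ref{size}. So if $R$ is large
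enough, Proposition \ref{close} gives
$\|F'(fx_n)-F'(fy_n)\|\leq3C\delta$ for large $n$. Hence $fx_n$ and $fy_n$ are
asymptotic.

Conversely, suppose $fx_n$ and $fy_n$ are asymptotic, and put $t=T'(fx_n)-R$
and $t'=T'(fy_n)-R$. In the same way we bound $U_{x_n,t}\circ\pi$ in terms of
$U_{y_n,t'-3\delta}\circ\pi$, and symmetrically. We can drop $\pi$, since it is
coarsely onto and the functions $U$ are $L$-Lipschitz. By Proposition
\ref{close}, $x_n$ and $y_n$ are asymptotic.

The first implication shows that $f$ extends continuously to $\overline V$,
and the second shows that the extension is injective on $\partial V$. By
Corollary \ref{null}, maps at bounded distance have the same boundary values.
If $f$ is a quasi-isometry, a quasi-inverse induces the inverse map.
\end{proof}

Applied to the identity, this shows that $\overline V$ does not depend on $o$
or $\kappa$, and is unaffected by bounded changes of $\mu$.

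\subsection{Verifying the $Z$-set condition}

Now let $V$ be the 1-skeleton of a uniformly contractible simplicial complex
$X$. Since the valence is bounded, $X$ is locally finite and
finite-dimensional.

Extend $F$ continuously to $X$ as follows. If $p\in X$ has barycentric
coordinates $\lambda_x$, the largest of which is $\lambda$, let
$F(p)=\max_x(\lambda_x/\lambda)F(x)$, the maximum being pointwise. A vertex
$x$ with $\lambda_x=\lambda$ is a {\it leading vertex} of $p$. It satisfies
\begin{equation}\label{leading}
F(x)\leq F(p)\leq\max\{F(x')\mid d(x,x')\leq1\}.
\end{equation}
Let $\overline X$ be the closure of the graph of $F$ in $X^+\times c_0(V)$. By
\eqref{leading} and Corollary \ref{null}, $\overline X=X\cup\partial V$ and the
nullity condition holds. The map $F$ extends continuously to $\overline X$.

We first construct a coarse version of the homotopy. For each $a\in V$ choose
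a sequence $o=c_0,\dots,c_k=a$ in $[o,a]$ with jumps $\leq L$, and put
$\gamma_a(s)=c_{\lfloor ks\rfloor}$ for $s\in[0,1]$. For $p\in\overline X$ and
$R\geq1$ define $s_a(p,R)$ to be 1 if $F(p)(a)\geq e^{-R}$, to be 0 if
$F(p)(a)\leq e^{-R-1/R}$, and to be affine in $F(p)(a)$ in between. Let
$$A(p,R)=\{\gamma_a(s_a(p,R))\mid a\in V\}.$$

By \eqref{decay}, $s_a(p,R)=0$ unless $h(a)\leq R+C$. So $A(p,R)$ is finite,
and $(p,R)$ has a neighborhood on which $A$ moves by at most $L$ in the
Hausdorff metric. There is a vertex $x$ with $u(a,x)\leq\kappa+L$ for all $a$
with $s_a(p,R)>0$: take a leading vertex if $p\in X$, and a vertex close to $p$
if $p\in\partial V$. By (U3), $U_{A(p,R)}(x)\leq C$. Let $z(p,R)$ be a join of
$A(p,R)$, so that
$$u(z(p,R),\cdot)\asymp U_{A(p,R)}.$$
From (U4) we get two properties.
\begin{enumerate}[(Z1)]
\item Every point of $\overline X\times[1,\infty)$ has a neighborhood whose
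  image under $z$ has diameter at most $C$.
\item If $x$ is a leading vertex of $p\in X$ and $R\geq T(x)$, then
  $x\in A(p,R)$, and hence $z(p,R)\approx x$.
\end{enumerate}

\begin{lemma}\label{coherent}
Suppose $p_n\in X$ goes to infinity and $R_n\to\infty$. Then $z_n=z(p_n,R_n)$
goes to infinity and $\|F(z_n)-F(p_n)\|\to0$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$, take $n$ large, and drop it from the notation. Let $x$
be a leading vertex of $p$ and let $t=\max\{T(x)-R,0\}$. By \eqref{leading},
$S(x,t)\subset A(p,R)$, so
$$U_{x,t}\lesssim U_{z,0}.$$

For the other direction, suppose $s_a(p,R)>0$. By \eqref{leading} there is a
vertex $x'$ with $d(x,x')\leq1$ and $\tau_{x'}(a)\geq T(x')-R-1/R$. Since also
$\tau_{x'}(a)\geq0$, Corollary \ref{null} gives $\tau_{x'}(a)\geq t-\delta$.
If $t<2\delta$, then $u(a,\cdot)\lesssim u(x,\cdot)\leq U_{x,t-2\delta}$. If
$t\geq2\delta$, apply Lemma \ref{compare}(i) to the inequality
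$U_{x',0}\lesssim U_{x,0}$. It shows that either $|a|<N$ or
$a\in S(x,t-2\delta)$, where $N$ depends only on $\delta$. In all cases
$u(a,\cdot)\lesssim N+U_{x,t-2\delta}$. By (U3) the same kind of bound holds
for every point of $[o,a]$, and so for $U_{A(p,R)}$. Therefore
$$U_{z,0}\lesssim_KU_{x,t-2\delta},$$
with $K$ depending only on $\delta$.

Since $T(x)-t=\min\{R,T(x)\}\to\infty$, Proposition \ref{close} applies. It
gives $T(z)\to\infty$, so $|z|\to\infty$ by Lemma \ref{size}, and it gives
$\|F(z)-F(x)\|\leq2C\delta$. Finally $\|F(x)-F(p)\|\to0$.
\end{proof}

\begin{proof}[Proof of part (2) of the Main Theorem]
Cover $\overline X\times[1,\infty)$ by open sets as in (Z1), and label each by
one of the values that $z$ takes on it. A partition of unity gives a
continuous map to a Rips complex of $V$. That complex is finite-dimensional,
so by uniform contractibility the inclusion of $V$ extends to a map from it to
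$X$ under which simplices have bounded images. The composition is a continuous
map $\Phi:\overline X\times[1,\infty)\to X$ at bounded distance from $z$.

Induction over the cells of $X\times X\times[0,1]$ gives a continuous map $c$
to $X$ such that $c(q,p,\cdot)$ is a path from $q$ to $p$, with diameter
bounded in terms of $d(q,p)$. Choose a continuous proper function
$\rho:X\to[1,\infty)$ with $\rho(p)\geq T(x)$ whenever $x$ is a leading vertex
of $p$. Define $\Psi:\overline X\times[1,\infty]\to\overline X$ by
$$\Psi(p,R)=\begin{cases}
p&\text{if }R=\infty,\\
c\bigl(\Phi(p,R),\,p,\,\min\{R-\rho(p),1\}\bigr)
 &\text{if }p\in X\text{ and }\rho(p)\leq R<\infty,\\
\Phi(p,R)&\text{otherwise.}
\end{cases}$$
On $\overline X\times[1,\infty)$ this map takes values in $X$. It is
continuous there because $\rho$ is proper, and it stays a bounded distance
from $z$ by (Z2). Near a point $(p,\infty)$ with $p\in X$ it is the projection
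to $X$.

It remains to check continuity when $(p_n,R_n)\to(\xi,\infty)$ with
$\xi\in\partial V$ and $R_n<\infty$. Since $X$ is dense and
$\Psi(\cdot,R_n)$ is continuous, we may assume $p_n\in X$. Then
$z(p_n,R_n)\to\xi$ by Lemma \ref{coherent}, and $\Psi(p_n,R_n)\to\xi$ by the
nullity condition.

Thus $\partial V$ is a $Z$-set. The homotopy $\Psi$ shows that $\overline X$
is $\epsilon$-dominated by the ANR $X$ for every $\epsilon>0$, so
$\overline X$ is an ANR by Hanner's theorem \cite{Han}. It is homotopy
equivalent to $X$, hence contractible, hence an AR. The maps
$\Psi(\cdot,R):\overline X\to X$ have arbitrarily small point preimages, so
$\dim\overline X=\dim X$.
\end{proof}

\section{Consequences}\label{consequences}

We first identify the boundary in two cases. For $0\leq t\leq T(x)$ let $x^t$
be a join of $S(x,t)$. By Lemma \ref{size}, $|x^t|$ is bounded in terms of
$T(x)-t$. Since $U_{x^t,0}\asymp U_{x,t}$, Proposition \ref{close} shows that
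\begin{equation}\label{flow}
\|F(x^t)-F(x)\|\to0\quad\text{and}\quad T(x^t)-(T(x)-t)\to0
\qquad\text{as }T(x)-t\to\infty.
\end{equation}

\begin{thm}\label{hyperbolic}
If $V$ is hyperbolic, with the median given by centers of triangles, then
$\overline V$ is the Gromov compactification.
\end{thm}

\begin{proof}
Intervals are now at bounded Hausdorff distance from geodesics. We must show
that two sequences $x_n,y_n$ going to infinity are asymptotic if and only if
$|x_n\wedge y_n|\to\infty$. Fix a large $R$, and put $t=T(x_n)-R$ and
$t'=T(y_n)-R$.

If the sequences are asymptotic, then $S(x_n,t)\subset I_{y_n}$ for large $n$,
by \eqref{easy}. So $x_n^t$ is a bounded distance from both $[o,x_n]$ and
$[o,y_n]$. By \eqref{flow} it is far from $o$ when $R$ is large.

Conversely, suppose $|x_n\wedge y_n|\to\infty$, and fix a small $\delta$. For
large $n$ the points $x_n^t$ and $y_n^{t'-2\delta}$ are a bounded distance from
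a single geodesic starting at $o$. By (U3), either
$U_{x_n,t}\lesssim U_{y_n,t'-2\delta}$ or
$U_{y_n,t'-2\delta}\lesssim U_{x_n,t}$. If $R$ is large in terms of $\delta$,
the second alternative is impossible, since Lemma \ref{compare}(ii) at $a=o$
would give $R\geq R+\delta$. So the first holds. The same is true with the
sequences exchanged, and Proposition \ref{close} applies.
\end{proof}

\begin{thm}\label{product}
If $V=V_1\times V_2$ has the product median and both factors are infinite,
then $\partial V$ is the join $\partial V_1*\partial V_2$. The join coordinate
of the limit of a sequence $(x_1,x_2)$ is the limit of $T(x_1)-T(x_2)$ in
$[-\infty,\infty]$.
\end{thm}

\begin{proof}
With the sum metric, $u(a,w)=u(a_1,w_1)+u(a_2,w_2)$. Let $x=(x_1,x_2)$. Lemma
\ref{transport} applies from $V_1$ to $V$, with $\phi(a_1)=(a_1,o_2)$ and
$\psi$ the projection. It also applies from $V$ to $V_1$, with $\phi$ the
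projection and $\psi(w_1)=(w_1,x_2)$. The same goes for $V_2$. Since
$U_{x,t}(w)\leq U_{x,t}(w_1,x_2)+U_{x,t}(x_1,w_2)$, for every $\delta$ there
is $K$ with
\begin{equation}\label{sum}
\sum_iU_{x_i,t+\delta}(w_i)\ \lesssim_K\ U_{x,t}(w)\ \lesssim_K\
\sum_iU_{x_i,t-\delta}(w_i).
\end{equation}
Let $T^*(x)=\max_iT(x_i)$, which is within $C$ of $T(x)$. Let $J(x)$ be the
function on $V_1\sqcup V_2$ equal to $\exp(\tau_{x_i}-T^*(x))$ on $V_i$. Every
limit of $J$ at infinity has the form $(\lambda_1\xi_1,\lambda_2\xi_2)$, with
$\xi_i\in\partial V_i$, $\lambda_i\geq0$ and $\max\lambda_i=1$. By
\eqref{flow} all such pairs occur. Since $\xi_i(o_i)=1$, they form the join.
It remains to show that $x_n$ and $y_n$ are asymptotic if and only if
$\|J(x_n)-J(y_n)\|\to0$. We drop the index $n$.

If $\|J(x)-J(y)\|\to0$, then \eqref{easy} holds in both factors with $T^*$ in
place of $T$. So \eqref{sum} verifies the hypotheses of Proposition
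\ref{close}, with $t=T^*(x)-R$, $t'=T^*(y)-R$ and $3\delta$ in place of
$\delta$.

Conversely, suppose the sequences are asymptotic, and put $t=T(x)-R$ and
$t'=T(y)-R$. Combine \eqref{easy} with \eqref{sum}, and evaluate at $w_2=y_2$
or at $w_1=y_1$. This gives $U_{x_i,t}\lesssim_{K'}U_{y_i,t'-3\delta}$ for
$i=1,2$, and symmetrically, with $K'$ independent of $R$. By Lemma
\ref{compare}(ii), the functions $\tau_{x_i}-t$ and $\tau_{y_i}-t'$ differ by
at most $4\delta$ wherever the larger is at least $N$. For large $R$ it
follows that $T^*(x)-t$ and $T^*(y)-t'$ differ by at most $4\delta$. As in the
proof of Proposition \ref{close}, $\|J(x)-J(y)\|\leq C\delta$.
\end{proof}

\begin{thm}\label{groups}
Suppose $G$ has a coarsely equivariant coarse median of finite rank and acts
geometrically on a contractible simplicial complex. Then $\partial G$ is an
$E\ZZ$-boundary of $G$, and every automorphism of $G$ that coarsely preserves
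the median extends to it.
\end{thm}

\begin{proof}
The complex $X$ has bounded valence and is uniformly contractible. Transfer
the coarse median to its vertex set $V$ by an orbit map. Part (1) of the Main
Theorem identifies $\partial V$ with $\partial G$, and part (2) gives a
$\ZZ$-structure. Elements of $G$, and the automorphisms in the statement, are
quasi-isometries that coarsely preserve the median, so they extend to
$\partial G$. By the nullity condition, the resulting action of $G$ on
$\overline X$ is by homeomorphisms.
\end{proof}

Cocompactly cubulated groups satisfy the hypotheses. So do hierarchically
hyperbolic groups. For these the median is given by \cite[Theorem 7.3]{BHS}.
They act metrically properly and coboundedly on injective spaces \cite{HHP},
and for the complex one can take the nerve of the cover by large open balls
centered on an orbit. The nerve is contractible because balls are convex for
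the bicombing of \cite{La}.

\begin{cor}
Every right-angled Coxeter group $W$ has an $E\ZZ$-boundary to which the action
of $\Aut(W)$ extends. Every right-angled Artin group has an $E\ZZ$-boundary to
which all untwisted automorphisms extend.
\end{cor}

\begin{proof}
By \cite[Proposition A]{Fi} these automorphisms coarsely preserve the medians
coming from the Davis and Salvetti complexes.
\end{proof}

\begin{cor}
Let $G$ be as in Theorem \ref{groups} and torsion-free, and suppose
$\phi\in\Aut(G)$ coarsely preserves the median. Then $G\rtimes_\phi\Z$ has an
$E\ZZ$-structure whose boundary is the suspension of $\partial G$.
\end{cor}

\begin{proof}
Guilbault, Healy and Pietsch \cite{GHP} prove this for every torsion-free group
with an $E\ZZ$-structure $(\overline X,Z)$, provided that continuous
$\phi$-equivariant and $\phi^{-1}$-equivariant self-maps of $X$ extend
continuously to $\overline X$. Such maps exist because $X/G$ is aspherical.
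They extend by Theorem \ref{groups} and the nullity condition.
\end{proof}

If the coarse median of a group is unique up to bounded error, then every
quasi-isometry of the group preserves it, and therefore extends to the
boundary. By Fioravanti-Sisto \cite{FS}, uniqueness holds for products of
non-elementary hyperbolic groups and for groups hyperbolic relative to such
products.

\section{Final remarks}

\subsection{Maps that do not extend}

Neither hypothesis on $f$ in the Main Theorem can be dropped. Give $\Z^2$ the
product median and use Theorem \ref{product}. By \eqref{sandwich} for the map
$n\mapsto2n$ of $\Z$ together with Proposition \ref{close}, or directly by part
(1) of the Main Theorem, stretching a coordinate extends to the boundary. The
shear $(x,y)\mapsto(x-y,y)$ does not. To see this, let $y$ run through the
integers near a large $n$, with $x=n$ fixed. By Corollary \ref{null} there are
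$k_n\to\infty$ such that $(n,n)$ and $(n,n-k_n)$ are asymptotic. More is true:
for $x=2n$ and $x'=n$ we have $|2n|\lesssim|n|$, and one computes from the
definition that $T(2n)-T(n)\to0$, so $(2n,n)$ and $(n,n)$ are asymptotic as
well. Their images $(n,n)$ and $(0,n)$ are not. We only sketch this example,
since it is not used above.

For quasi-convexity, take a monotone staircase in $\Z^2$ whose successive
segments grow so fast that $T(x_1)-T(x_2)$ is unbounded in both directions
along it. This is a median-preserving isometric embedding of a ray, and by
Theorem \ref{product} it has no limit in $\partial\Z^2$.

\subsection{The role of the median and of the complex}

The space $\partial G$ and its naturality need only the coarse median. The
contractible complex in Theorem \ref{groups} is a hypothesis, and we have not
tried to construct one in general. If the median is not coarsely equivariant,
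the same proof still gives a $\ZZ$-structure.

A group can carry many coarse medians. Mangioni \cite{Ma} finds a continuum of
them on mapping class groups. We do not know how the resulting boundaries are
related to each other, or to those of \cite{Ha,DMS}.

\end{document}
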